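\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Aut}{Aut}
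\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Spaces of transverse contact structures on Seifert fibered spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a closed Seifert fibered space over an oriented hyperbolic orbifold, the space of contact structures transverse to the fibers is homotopy equivalent to the space of all contact structures isotopic to a transverse one. We then compute this homotopy type in two ranges of the Euler number $e$. For a Boothby--Wang bundle of genus $g$ with $e\le-2g$ it is trivial, and the contactomorphism group is homotopy equivalent to the group of strict contactomorphisms. For $|\chi|/2<e<|\chi|$, where $\chi$ is the Euler characteristic of the base, it is that of a space of vortices. For circle bundles in this range, the classifying space of the contactomorphism group is the moduli space of Riemann surfaces with an effective divisor of degree $2g-2-e$. We also obtain a closed contact $3$-manifold whose contactomorphism group is contractible.
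\end{abstract}

\maketitle

\section{Introduction}

Contact structures transverse to a Seifert fibration are among the basic examples in dimension three. They include the Boothby--Wang structures and the links of quasi-homogeneous surface singularities. Their existence and their isotopy classes have been studied by Giroux \cite{Gi2}, Honda \cite{Ho2}, Ghiggini \cite{Gh} and Massot \cite{Ma}, among others.

Much less is known about families. Eliashberg and Mishachev \cite{EM} proved that the tight contact structures on a ball form a contractible space. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} built on this to treat handlebodies, $S^1\times S^2$ and Legendrian circle bundles with boundary. Fern\'andez and Min \cite{FM} treated Legendrian Seifert fibrations with boundary. For closed manifolds, Giroux and Massot \cite{GM} computed the contact mapping class groups of Legendrian circle bundles, and Min \cite{Min} those of the standard lens spaces. This article is about the following question.

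\begin{question}\label{q:main}
Let $\xi$ be transverse to the fibers of a closed Seifert fibered space $M$. What are the homotopy types of the space of contact structures isotopic to $\xi$ and of the group $\Cont(M,\xi)$?
\end{question}

When the base is hyperbolic and $\xi$ is not isotopic to a structure tangent to the fibers, we know of no earlier computation even of $\pi_0\Cont(M,\xi)$.

We start from the main idea of \cite{FM}: a whole family of contact structures can be cut along vertical annuli, provided that the boundary of each annulus has maximal twisting. In \cite{FM} the maximal curves are supplied by $\partial M$, and the holonomy of the dividing curves on the annuli cannot change. Neither is true here. We use the annuli twice, first to produce maximal fibers in families and then to cut, and we keep track of the holonomy.

\subsection{Main results}
Let $\pi\colon M\to\Sigma$ be a closed Seifert fibered space with oriented fibers, over an oriented orbifold with Euler characteristic $\chi<0$. We write $|\Sigma|$ for the underlying surface and $e$ for the Euler number, which is negative for Boothby--Wang bundles. Let $\cH$ be the space of contact structures positively transverse to the fibers, and let $\cX\supset\cH$ be the space of all contact structures isotopic to an element of $\cH$.

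\subsubsection{Transverse contact structures}
Our first result holds for every Euler number.

\begin{theorem}\label{thm:transverse}
The inclusion $\cH\hookrightarrow\cX$ is a homotopy equivalence.
\end{theorem}

This turns Question~\ref{q:main} into a question about circle diffeomorphisms. Let $\widetilde{\mathcal D}$ be the group of increasing diffeomorphisms of $\R$ that commute with $t\mapsto t+1$. Let $\Diff^+(M)$ be the group of diffeomorphisms that preserve the orientation of $M$ and the free homotopy class of the oriented regular fiber.

\begin{theorem}\label{thm:BW}
Let $M$ be a circle bundle over a closed surface of genus $g\ge2$.
\begin{itemize}
\item[(i)] The space $\cX$ is homotopy equivalent to
\[
U_{g,e}=\Bigl\{(a_1,b_1,\dots,a_g,b_g)\in\widetilde{\mathcal D}^{2g}:\ \prod_{i=1}^g[a_i,b_i](t)<t-e\ \text{ for all }t\Bigr\}.
\]
\item[(ii)] If $e\le-2g$, then $\cX$ is contractible. If $\Theta$ is a Boothby--Wang form and $\Cont(M,\Theta)$ is its group of strict contactomorphisms, then both inclusions
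\[
\Cont(M,\Theta)\hookrightarrow\Cont(M,\ker\Theta)\hookrightarrow\Diff^+(M)
\]
are homotopy equivalences.
\end{itemize}
\end{theorem}

The inequality in (i) is Giroux's existence criterion for transverse contact structures \cite{Gi2}; see \cite{Bow} for its relation with foliations. The first inclusion in (ii) was studied by Casals and Sp\'a\v{c}il \cite{CS}.

\subsubsection{Vortices}
For large $e$ the answer is different. Let $L$ be the orbifold line bundle whose unit circle bundle is $M$, and let $K_\Sigma$ be the orbifold canonical bundle. Let $d$ be the degree of the desingularization of $K_\Sigma\otimes L^{-1}$ (see Section~\ref{sec:vortices}). For a circle bundle, $d=2g-2-e$.

\begin{theorem}\label{thm:vortex}
Suppose that $|\chi|/2<e<|\chi|$ and $\xi\in\cX$. Then $d\ge0$, and there is a homotopy fibration
\[
S^1\times H^1(|\Sigma|;\Z)\longrightarrow\cX\longrightarrow\Sym^d|\Sigma|.
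\]
The classifying space of $\Cont(M,\xi)\cap\Diff_0(M)$ is homotopy equivalent to the universal abelian cover of $\Sym^d|\Sigma|$. If $|\Sigma|$ is a sphere, then $\cX\simeq S^{2d+1}$.
\end{theorem}

Symmetric products also describe the components of the $\mathrm{PSL}_2(\R)$ character variety \cite{Hi} and the monopoles on Seifert fibered spaces \cite{MOY}. Our contact forms are modeled on Hitchin's connections, but we use no gauge theory.

\begin{corollary}\label{cor:moduli}
Let $M$ be a circle bundle of genus $g$ with $g\le e\le2g-3$, and let $\xi\in\cH$. Then $B\Cont(M,\xi)$ is homotopy equivalent to the homotopy quotient $\Sym^d\Sigma\hq\Diff^+(\Sigma)$. In particular:
\begin{itemize}
\item[(i)] If $d=1$, then $\Cont(M,\xi)$ is homotopy equivalent to the mapping class group of $\Sigma$ with one marked point.
\item[(ii)] If $d\ge2$, then $\pi_0\Cont(M,\xi)\cong\pi_0\Diff^+(M)$, and $\pi_k\Cont(M,\xi)\cong\pi_{k+1}\Sym^d\Sigma$ for $k\ge1$.
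\end{itemize}
\end{corollary}

\begin{corollary}\label{cor:contractible}
The Seifert fibered space $M(-2;\frac12,\frac23,\frac{17}{19})$ carries a universally tight contact structure whose contactomorphism group is contractible.
\end{corollary}

We know of no earlier closed contact manifold with this property.

\subsection*{Further questions}
Theorem~\ref{thm:BW}(i) covers all circle bundles of genus at least two, but we have not computed the homotopy type of $U_{g,e}$ for $-2g<e<g$. We expect the following question to have a positive answer.

\begin{question}
Is $\cH$ contractible whenever $e<0$?
\end{question}

\subsection{Notation and conventions}
Contact structures are positive and cooriented, and contactomorphisms preserve the coorientation. A \emph{family} is parametrized by a compact polyhedron. A condition imposed \emph{near} a set must hold on a neighborhood that is locally independent of the parameter. Homotopy equivalences are weak homotopy equivalences, defined by means of such families.

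\begin{itemize}
\item The fibers are the orbits of an effective action of $\R/2\pi\Z$, generated by $R$. We orient $M$ as base times fiber. A connection form $\Theta$ has $d\Theta=\pi^*\Omega$, and $e=-\frac1{2\pi}\int_\Sigma\Omega$.
\item $\widehat M\cong\R^2\times S^1$ is the cover associated with a regular fiber. Twisting numbers are measured against the framing given by the fibration.
\item On $D^2\times S^1$ we use coordinates $(\rho,\psi,\theta)$, with $(\rho,\psi)$ polar. The slope of a curve on the boundary is $d\theta/d\psi$.
\item A \emph{graph} $G\subset\Sigma$ is a finite embedded graph that misses the cone points. It may have isolated vertices. It is \emph{filling} if each component of its complement is a disk with at most one cone point.
\item The \emph{faces} of a filling graph are the closed disks $\Delta$ left after removing a small open regular neighborhood. The solid torus $V=\pi^{-1}(\Delta)$ is finitely covered by a solid torus $\widetilde V=\widetilde\Delta\times S^1\subset\widehat M$.
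\item A \emph{band} for $G$ is a family of parallel arcs $\gamma_t$, $t\in(0,1)$, with common endpoints on $G$. Their interiors are disjoint from each other, from $G$ and from the cone points.
\end{itemize}

\subsection*{Outline}
Section~\ref{sec:convex} collects facts about convex surfaces and sets up the cutting procedure for families. Section~\ref{sec:vortices} constructs contact structures from vortices. In Section~\ref{sec:legendrian} we find Legendrian fibers in families and identify $\cX$ with a space of vortices. In Section~\ref{sec:transverse} we prove Theorem~\ref{thm:transverse}. The remaining results are deduced in Section~\ref{sec:groups}.

\section{Convex surfaces and families}\label{sec:convex}

In this section we recall the results that we use and explain how to apply them to families.

\subsection{Convex surface basics}

\begin{theorem}[Giroux \cite{Gi1}, Honda \cite{Ho1}]\label{thm:flex}
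Let $S$ be a compact surface in a contact manifold. If $S$ has boundary, assume that $\partial S$ is Legendrian and that $S$ is convex near it.
\begin{itemize}
\item[(i)] A small perturbation fixed near $\partial S$ makes $S$ convex. If the contact structure is tight and $S$ is not a sphere, the dividing set $\Gamma$ has no contractible closed component.
\item[(ii)] Suppose that $S$ is convex for $\xi$ and $\xi'$, which agree near $\partial S$, and that the two signed dividing sets are isotopic rel $\partial S$. Then an isotopy supported in an arbitrarily small neighborhood of $S$, and fixed near $\partial S$, makes $\xi$ equal to $\xi'$ near $S$.
\item[(iii)] Suppose that $S$ is convex, that $c$ is a simple closed curve transverse to $\Gamma$, and that every component of $S\setminus c$ meets $\Gamma$. Then an isotopy near $S$ makes $c$ Legendrian, with twisting $-\frac12|c\cap\Gamma|$ relative to $S$.
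\end{itemize}
\end{theorem}

Consider a solid torus with convex boundary. Let $2(v+1)$ be the minimal number of points in which a meridian meets $\Gamma$. Let $r$ be the Euler number of the contact structure on a meridional disk, relative to the tangent field of a Legendrian ruling of the boundary. It does not depend on the slope of the ruling, and it is the rotation number of a Legendrian meridian.

\begin{theorem}[Honda \cite{Ho1}]\label{thm:honda}
Let $V=D^2\times S^1$ be tight, with convex boundary of dividing slope $\sigma$.
\begin{itemize}
\item[(i)] We have $\sigma\ne0$. If $\sigma>0$, then $V$ contains a Legendrian core with twisting $0$.
\item[(ii)] We have $|r|\le v$.
\item[(iii)] Suppose that $V$ is universally tight and has two dividing curves, and that $\sigma\le-2$. Then $|r|=v$. Moreover, $V$ contains solid tori isotopic to $V$ with two dividing curves of slope $-2$, and each of them has relative Euler number $r/v=\pm1$.
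\end{itemize}
\end{theorem}

The last assertion holds because $|r|=v$ forces all the basic slices between the slopes $-1$ and $\sigma$ to have the same sign.

\begin{theorem}[Eliashberg--Mishachev \cite{EM}]\label{thm:EM}
The space of tight contact structures on a ball that agree with a given tight one near the boundary is contractible.
\end{theorem}

The theorem is stated in \cite{EM} for a standard boundary. The general case follows because every collar of the boundary contains a standard sphere.

\subsection{Homotopical covers}
We replace the microfibration trick of \cite{FMP,FM} by a standard simplicial argument (compare \cite{GRW}).

\begin{definition}
Subspaces $X_i\subset X$, $i\in I$, form a \emph{homotopical cover} if, for every family $K\to X$ and every finite set $I_0\subset I$, there is a homotopy of the family with two properties.
\begin{itemize}
\item[(a)] An open subset of $K$ that is sent into $X_i$, with $i\in I_0$, is sent into $X_i$ throughout the homotopy.
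\item[(b)] At the end, $K$ is covered by open sets, each of which is sent into some $X_i$.
\end{itemize}
\end{definition}

For a finite nonempty set $S\subset I$ we write $X_S=\bigcap_{i\in S}X_i$.

\begin{lemma}\label{lem:cover}
Let $(Y_i)$ and $(X_i)$ be homotopical covers of $Y$ and $X$, and let $F\colon Y\to X$ send $Y_i$ into $X_i$. If every map $Y_S\to X_S$ is a homotopy equivalence, then so is $F$.
\end{lemma}

\begin{proof}
Let $X^\sharp$ be the space of pairs $(x,w)$, where $w$ is a finitely supported probability measure on $I$ and $x\in X_i$ whenever $w_i>0$. We claim that $X^\sharp\to X$ is a homotopy equivalence.

Take a family $D^k\to X$ with a lift $w$ over $\partial D^k$. We may assume that the family is radially constant on a collar, and extend $w$ over that collar. Apply the definition, with $I_0$ the set of indices used by $w$. By (a), $w$ remains a lift during the homotopy. By (b), a partition of unity gives a lift $w'$ over all of $D^k$ at the end. Interpolating linearly between $w$ and $w'$ across the collar proves the claim. The same holds for $Y$.

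The open sets $\{w_i>0\}$ cover $X^\sharp$, and their intersection over $i\in S$ deformation retracts onto $X_S$. Hence $Y^\sharp\to X^\sharp$ is a homotopy equivalence on all finite intersections of an open cover, and so is a homotopy equivalence \cite{McC}.
\end{proof}

\begin{proposition}\label{prop:induction}
Let $F\colon Y\to X$ send $Y_G$ into $X_G$ for every nonempty graph $G$, where $X_{G\cup G'}=X_G\cap X_{G'}$ and likewise for $Y$. Assume the following.
\begin{itemize}
\item[(1)] The $X_{\{x\}}$, for $x$ a regular point, form a homotopical cover of $X$, and likewise for $Y$.
\item[(2)] For every band, the $X_{G\cup\gamma_t}$ form a homotopical cover of $X_G$, and likewise for $Y$.
\item[(3)] If $G$ is filling, then $Y_G\to X_G$ is a homotopy equivalence.
\end{itemize}
Then $F$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Let $c(G)$ be the least number of arcs with endpoints on $G$ that must be added to make it filling. If $c(G)>0$, thicken one arc of a minimal system to a band. Adding any finite nonempty set of arcs of this band decreases $c$. By (2), (3) and Lemma~\ref{lem:cover}, induction on $c(G)$ shows that $Y_G\to X_G$ is a homotopy equivalence for all nonempty $G$. Now apply Lemma~\ref{lem:cover} to (1).
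\end{proof}

The next lemma produces homotopical covers from statements about a single contact structure.

\begin{lemma}\label{lem:patch}
Let $\xi_s=\ker\alpha_s$, $s\in K$, be a family with $\dim K=k$. Let $K'\subset K$ be compact, and let $W_0,\dots,W_k$ be disjoint open subsets of the manifold. Suppose that for each $j$ and each $s_0\in K'$ we are given a compact set $C\subset W_j$ and an isotopy $g_t$ supported in $C$.

Then the family has a homotopy, supported in $\bigcup W_j$ and in an arbitrarily small neighborhood of $K'$, with the following result. Every point of $K'$ has a neighborhood on which, for some $j$ and $s_0$, the new structures equal $(g_1)_*\xi_{s_0}$ near $C$, and are given on $W_j\setminus C$ by pointwise convex combinations of $\alpha_s$ and $\alpha_{s_0}$.
\end{lemma}

\begin{proof}
Fix $j$ and $s_0$. Let $\beta$ be a cutoff function supported in $W_j$ and equal to $1$ near $C$. For $s$ in a neighborhood $O(j,s_0)$ of $s_0$, the forms $(1-t\beta)\alpha_s+t\beta\alpha_{s_0}$ are contact for all $t\in[0,1]$. Follow this path by the isotopy $g_t$. We get a homotopy over $O(j,s_0)$, supported in $W_j$, with the required result.

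Take the barycentric subdivision of a fine triangulation of $K$, and color each vertex by the dimension of the simplex of which it is the barycenter. Open stars of the same color are disjoint. If the triangulation is fine enough, each star of color $j$ that meets $K'$ lies in some $O(j,s_0)$. Choose cutoff functions $\chi_v$, compactly supported in these stars, such that the interiors of the sets $\{\chi_v=1\}$ cover $K'$. Over the star of $v$, run the corresponding homotopy up to time $\chi_v(s)$. Homotopies of different colors have disjoint supports, so they can be run simultaneously.
\end{proof}

\subsection{Solid tori}
The following is essentially contained in \cite{FMP}. We include a proof.

\begin{proposition}\label{prop:solid}
Let $(V,\eta)$ be a tight solid torus. Assume one of the following.
\begin{itemize}
\item[(a)] The boundary is convex and $|r|=v$.
\item[(b)] There is a family of parallel meridional disks $D_t$ with transverse boundary and radial characteristic foliation.
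\end{itemize}
Let $\cS$ be the space of tight contact structures that equal $\eta$ near $\partial V$ and have the same relative Euler class as $\eta$. Then $\cS$ is contractible.
\end{proposition}

\begin{proof}
In case (a), a given family agrees with $\eta$ on a collar. Moving $\partial V$ inside this collar, we may assume that it is ruled by Legendrian meridians, and we choose parallel convex meridional disks $D_t$. In both cases, let $\cS_t$ consist of the structures that equal $\eta$ near $D_t$. Finitely many disks cut $V$ into balls, so every finite intersection of the $\cS_t$ is contractible by Theorem~\ref{thm:EM}. By Lemma~\ref{lem:cover}, with $Y=\{\eta\}$, it suffices to show that the $\cS_t$ form a homotopical cover. By Lemma~\ref{lem:patch}, applied to disjoint neighborhoods of $k+1$ disks, it suffices to move a single $\xi\in\cS$ into $\cS_t$ by an isotopy supported near $D_t$ and fixed near $\partial V$.

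In case (a), make $D_t$ convex. Since $|r|=v$, its $v+1$ dividing arcs cut off half-disks of one sign, and this sign is the same as for $\eta$. Apply Theorem~\ref{thm:flex}(ii).

In case (b) we have $\slk(\partial D_t)=-1$. By \cite{El}, all singular points except one elliptic point can be eliminated. We may assume that near this point the disk is $\{z=0\}$ in a chart with contact form $dz+\rho^2d\psi$. The foliation now differs from the radial one only by a holonomy diffeomorphism of the circle. By Gray's theorem, any small change of holonomy is realized by perturbing the disk over an annulus. The model is invariant under $(\rho,z)\mapsto(\lambda\rho,\lambda^2z)$, so we can do this on as many disjoint concentric annuli as we like, and make the holonomy trivial. The characteristic foliation determines the germ up to isotopy, which finishes the proof.
\end{proof}

\subsection{Radial coordinates}\label{sub:radial}
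We recall a normal form that goes back to \cite{Gi2}. Let $\eta$ be positively transverse to the fibers of $D^2\times S^1$. Let $\vartheta$ be the circle-valued function that equals $\theta$ on the central fiber and is constant along the Legendrian lifts of the rays. In the coordinates $(\rho,\psi,\vartheta)$,
\begin{equation}\label{eq:radial}
\eta=\ker(d\vartheta+w\rho^2d\psi),\qquad \rho^{-1}\partial_\rho(w\rho^2)>0,
\end{equation}
for a smooth function $w$. Conversely, any such pair $(\vartheta,w)$ with $R\vartheta>0$ defines a transverse contact structure. The map $(\rho,\psi,\vartheta)\mapsto(\rho\sqrt w,\psi,\vartheta)$ is a contact embedding into
\[
\mathbb S=(\R^2\times S^1,\ \ker(d\theta+\rho^2d\psi)).
\]
The manifold $\mathbb S$ is universally tight. It is the complement of a Hopf circle in the standard $S^3$, and its core is a transverse unknot with $\slk=-1$ whose product framing is the Seifert framing.

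Let $\xi\in\cX$, and consider positively transverse curves that are isotopic to an oriented regular fiber. A trivialization of the lift of $\xi$ to $\widehat M$, compared with the fibration framing, assigns a self-linking number to their lifts. It is well defined up to a common additive constant. We call such a curve \emph{maximal} if its lifts maximize this number. By Gray's theorem, maximality is preserved by deformations of $\xi$ that keep the curve transverse. The embedding above and Bennequin's inequality \cite{Be} give the following.

\begin{lemma}\label{lem:bennequin}
Let $\xi\in\cX$. Every compact subset of $\widehat M$ embeds into $\mathbb S$, preserving the coorientation and the framed isotopy class of the oriented fiber. In particular, $\xi$ is universally tight, and Legendrian curves isotopic to a regular fiber have negative twisting. If $\xi\in\cH$, then the regular fibers are maximal. \qed
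\end{lemma}

\section{Vortices}\label{sec:vortices}

In this section we construct the model families of contact structures.

\subsection{Definitions and properties}
Fix a complex structure on $\Sigma$ and an integer $m\ge1$. Consider complex $1$-forms $\varphi$ on $M$ that are pointwise pullbacks of $(1,0)$-covectors and satisfy $\mathcal L_R\varphi=im\varphi$. On $\widehat M$ they have the form $e^{im\theta}u(z)\,dz$. They are the sections of the orbifold line bundle $E_m=K_\Sigma\otimes L^{-m}$, whose degree is
\[
\delta_m=-\chi-me.
\]
A \emph{vortex of weight $m$} is a pair $(\Theta,\varphi)$, where $\Theta$ is a connection form, $\varphi\not\equiv0$, and
\begin{equation}\label{eq:vortex}
d\varphi=im\,\Theta\wedge\varphi .
\end{equation}
This says that $\varphi$ is holomorphic for the holomorphic structure on $E_m$ defined by $\Theta$. We denote the space of vortices by $\cP^m$.

Near a cone point of order $p_i$, the function $u$ is a nonvanishing smooth function times $z^{k_i}P(z^{p_i})$. Here $P$ is a polynomial, and $0\le k_i<p_i$ depends only on $E_m$. After the factors $z^{k_i}$ are discarded, the zeros of $\varphi$ form an effective divisor on $|\Sigma|$ of degree $d_m=\delta_m-\sum k_i/p_i$. We put $d=d_1$.

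The group $\cG=C^\infty(\Sigma,\C^*)\simeq S^1\times H^1(|\Sigma|;\Z)$ acts on $\cP^m$ by $h\cdot(\Theta,\varphi)=(\Theta+a_h,h\varphi)$. Here $a_h$ is the real $1$-form for which $dh/h-im\,a_h$ has type $(1,0)$. Two vortices with the same divisor differ by a unique element of $\cG$. Conversely, take a section that has the above local form at its zeros. Then \eqref{eq:vortex} determines a smooth $\Theta$, so every divisor occurs, continuously in local families. Thus
\begin{equation}\label{eq:bundle}
\cG\longrightarrow\cP^m\longrightarrow\Sym^{d_m}|\Sigma|
\end{equation}
is a principal bundle, and $\cP^m$ is empty if $d_m<0$.

\subsection{Contact structures from vortices}
Given a vortex and a function $f\colon\Sigma\to[0,\infty)$, let $\alpha=\re\varphi+f\Theta$. By \eqref{eq:vortex}, $d\re\varphi=-m\,\Theta\wedge\im\varphi$, and so
\begin{equation}\label{eq:volume}
\alpha\wedge d\alpha=\bigl(m\re\varphi\wedge\im\varphi+\re\varphi\wedge df+f^2\Omega\bigr)\wedge\Theta .
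\end{equation}
We call $(\Theta,\varphi,f)$ \emph{admissible} if $\Omega>0$, $f>0$ and $df=0$ at every zero of $\varphi$.

Write $\Omega=\kappa\,\mathrm{vol}$ and $\re\varphi\wedge\im\varphi=|\varphi|^2\mathrm{vol}$. If $f$ is replaced by $tf$, the bracket in \eqref{eq:volume} is at least $m|\varphi|^2-t|\varphi||df|+t^2f^2\kappa$. Near the zeros of $\varphi$ we have $|df|^2<4mf^2\kappa$, so this is positive for all $t>0$. Elsewhere it is positive for small $t$. Hence every family of admissible triples gives contact forms once $f$ is scaled down.

Let $\cV^m$ be the space of admissible triples for which $\re\varphi+tf\Theta$ is contact for all $t\in(0,1]$. For a graph $G$, let $\cV^m_G$ be the subspace where $f=0$ near $G$. Let $\cP^m_G$ be the space of vortices with no zero on $G$.

\begin{lemma}\label{lem:model}
\leavevmode
\begin{itemize}
\item[(i)] The assignment $(\Theta,\varphi,f)\mapsto\ker\alpha$ maps $\cV^m$ into $\cX$.
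\item[(ii)] The maps $\cV^m\to\cP^m$ and $\cV^m_G\to\cP^m_G$ are homotopy equivalences.
\item[(iii)] The spaces $\cV^m_G$ satisfy conditions (1) and (2) of Proposition~\ref{prop:induction}.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), interpolate linearly between $f$ and $1$ and scale down. The resulting path ends in $\cH$.

For (ii), note that acting by $e^u$, with $u$ real, changes $\Omega$ by a nonzero multiple of the Laplacian of $u$. So the functions $u$ that make $\Omega$ positive at the zeros form a nonempty convex set. The functions $f$ that are admissible and vanish near $G$ also form a nonempty convex set. In both cases a choice can be made that works for all nearby vortices; for $f$, take it equal to $1$ near the zeros. Partitions of unity and scaling then lift any family, relative to a given lift on a subcomplex.

For (iii), each $\varphi$ has finitely many zeros, so it has none on some point, and none on some arc of a given band. Multiply $f$ by cutoff functions that kill it near these points or arcs, locally in the parameter, and scale down. This never shrinks the set where $f$ vanishes.
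\end{proof}

\section{Legendrian fibers}\label{sec:legendrian}

In this section we study contact structures that are tangent to the fibers over a graph. We then show that every family can be made tangent to suitable fibers.

\subsection{Filling graphs}
We say that $\xi$ is \emph{$m$-fibered near $G$} if, over a neighborhood of $G$, the fibers are Legendrian with twisting $-m$. Let $\cF^m_G\subset\cX$ be the space of such structures. The construction above maps $\cV^m_G$ into $\cF^m_G$.

Locally, an $m$-fibered structure is the kernel of $\re(e^{i(m\theta+h)}dz)$, where $m+\partial_\theta h>0$. Deform $h$ linearly to its average over the fibers. This shows that the space $\mathfrak G$ of $m$-fibered germs along $G$ is homotopy equivalent to the space of nowhere zero sections of $E_m$ along $G$. Along a path in $\mathfrak G$, the germs differ by fiberwise diffeomorphisms, and these can be cut off. So the restriction map $\cF^m_G\to\mathfrak G$ is a fibration.

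\begin{proposition}\label{prop:filling}
If $G$ is filling, then $\cV^m_G\to\cF^m_G$ is a homotopy equivalence. Moreover, for every $\xi\in\cF^m_G$, the solid torus over each face has $r=-v$.
\end{proposition}

\begin{proof}
\emph{Step 1: winding numbers.} Let $\xi\in\cF^m_G$. We may assume that $\xi=\ker\re(e^{im\theta}u\,dz)$ over the lift of a neighborhood of $G$. For a face $\Delta$, let $v$ be the winding number of $u$ along $\partial\widetilde\Delta$. A vector field $\nu$ transverse to $\partial\widetilde\Delta$ lifts to a contact vector field. So $\partial\widetilde V$ is convex, with dividing set $\{\re(e^{im\theta}u\,dz(\nu))=0\}$. This set is isotopic to $\{m\theta+(v+1)\psi\in\pi\Z\}$. It has $2\gcd(m,v+1)$ components, of slope $-(v+1)/m$.

By Theorem~\ref{thm:honda}(i) and Lemma~\ref{lem:bennequin}, we have $v\ge0$. Thus $v$ agrees with the number defined before Theorem~\ref{thm:honda}, and $r$ is the Euler number relative to $R$. Both are the same for $V$ as for $\widetilde V$. Let $\mathfrak G^+\subset\mathfrak G$ be the union of the components on which $v\ge0$ for all faces. We have shown that $\cF^m_G$ maps into $\mathfrak G^+$.

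\emph{Step 2: the map $\cV^m_G\to\mathfrak G^+$ is a homotopy equivalence.} For a face without a cone point, put $j=v$. For a face with a cone point, write $v=k_i+p_ij$. Then $v\ge0$ if and only if $j\ge0$, and the numbers $j$ add up to $d_m$. Fix these numbers. The divisors with $j$ points in each component of $|\Sigma|\setminus G$ form a contractible component of $\Sym^{d_m}(|\Sigma|\setminus G)$. By \eqref{eq:bundle}, the corresponding part of $\cP^m_G$ is homotopy equivalent to a single $\cG$-orbit.

Two sections along $G$ with the same numbers $j$ differ by a map $G\to\C^*$ that has degree zero around every face. Restriction from $\cG$ to the group of such maps is a homotopy equivalence. The claim now follows from Lemma~\ref{lem:model}(ii).

\emph{Step 3: the models have $r=-v$.} Put $\beta=\re\varphi$, and let $\beta^\sharp$ be the dual horizontal vector field. Then $|\beta|^2R-f\beta^\sharp$ is a section of $\ker\alpha$. It is a positive multiple of $R$ near $G$, and it vanishes only over the zeros of $\varphi$. There $\ker\alpha$ projects isomorphically to $T\Sigma$, preserving orientation, and the index of $\beta^\sharp$ is minus the order of the zero. So $r=-v$.

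\emph{Step 4: every $\xi\in\cF^m_G$ has $r=-v$.} By Step 2 and the fibration property, we may assume that $\xi$ agrees with a model $\eta$ near $G$. Suppose that some face has $r>-v$ for $\xi$. Then $v\ge1$ by Theorem~\ref{thm:honda}(ii).

Choose $2m$ lifts of this face to the plane. Join them to form one disk, using strips that lie in the region where $\xi$ is fibered. Let $W\subset\widehat M$ be the solid torus over this disk. Both invariants are additive, so $W$ has winding number $2mv$ and relative Euler number $2mr$. By Step 1, $\partial W$ has two dividing curves, of slope $-(2mv+1)/m<-2$. It is universally tight, so Theorem~\ref{thm:honda}(iii) gives $r=v$. Thus $(W,\xi)$ contains a solid torus of slope $-2$ with relative Euler number $+1$. By Step 3, $(W,\eta)$ contains one with relative Euler number $-1$.

By Lemma~\ref{lem:bennequin}, both of these solid tori embed into $\mathbb S$. They lie in a convex perturbation of $\{\rho^2\le n\}$ with two dividing curves, for a large integer $n$. This contradicts Theorem~\ref{thm:honda}(iii).

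\emph{Step 5.} Consider the fiber of $\cF^m_G\to\mathfrak G^+$ over the germ of a model $\eta$. By Step 4, it is contained in the product over the faces of the spaces $\cS$ of Proposition~\ref{prop:solid}(a). This product is contractible and contains $\eta$, so it is the whole fiber. Hence $\cF^m_G\to\mathfrak G^+$ is a homotopy equivalence, and Step 2 finishes the proof.
\end{proof}

\subsection{Anchors}
The next lemma is the single-structure step in \cite{Gi2,Ho2,FM}.

\begin{lemma}\label{lem:annulus}
Let $\xi\in\cX$, and let $U\subset\Sigma$ be an open disk without cone points.
\begin{itemize}
\item[(i)] Suppose that $\pi^{-1}(U)$ contains a Legendrian core with twisting $-m$. Then an isotopy compactly supported in $\pi^{-1}(U)$ makes $\xi$ $m$-fibered near a point of $U$.
\item[(ii)] Let $\gamma\subset U$ be an arc, and suppose that $\xi$ is $m$-fibered near its endpoints. Then either $\pi^{-1}(U)$ contains a Legendrian core with twisting greater than $-m$, or $\xi$ can be made $m$-fibered near $\gamma$. In the second case the isotopy is supported arbitrarily close to $\pi^{-1}(\gamma)$ and away from its boundary.
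\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from isotopy extension and the Legendrian neighborhood theorem.

For (ii), make the annulus $\pi^{-1}(\gamma)$ convex. Its dividing set has $2m$ endpoints on each boundary component. Suppose that fewer than $2m$ arcs cross the annulus. Choose a core circle that meets each crossing arc once and misses the rest of the dividing set. Theorem~\ref{thm:flex}(iii) makes it Legendrian with twisting greater than $-m$.

Otherwise, by tightness, the dividing set consists of exactly $2m$ crossing arcs. Extend the germs at the endpoints to an $m$-fibered germ along $\gamma$. By changing the winding number of the corresponding section of $E_m$ along $\gamma$, we obtain every signed system of $2m$ crossing arcs. Apply Theorem~\ref{thm:flex}(ii).
\end{proof}

A regular point $x$ is an \emph{anchor of order $m$} for $\xi$ if $\xi\in\cF^m_{\{x\}}$. The anchor is \emph{terminal} if the path component of $\xi$ in $\cF^m_{\{x\}}$ meets the image of $\cV^m_{\{x\}}$. The following proposition provides the curves that $\partial M$ provides in \cite{FM}.

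\begin{proposition}\label{prop:anchors}
Let $\xi_s$, $s\in K$, be a family in $\cX$, and let $Q\subset\Sigma$ be finite. After a homotopy that is constant near $\pi^{-1}(Q)$, the space $K$ is covered by finitely many open sets $O_i$ with the following property. There is a point $x_i\notin Q$ that is a terminal anchor of a fixed order $m_i$ for the family over $O_i$.
\end{proposition}

\begin{proof}
Let $k=\dim K$. Choose $k+1$ disjoint disks that miss $Q$ and the cone points. For each $s$, the solid torus over each disk contains a Legendrian core, and its twisting is negative. By Lemmas~\ref{lem:annulus}(i) and~\ref{lem:patch}, we may assume that $K$ is covered by finitely many connected open sets $O_i$ with anchors $x_i\notin Q$ of orders $m_i$. Each anchor is terminal either on all of $O_i$ or nowhere on it.

Among the anchors that are not terminal, choose one of largest order, say $x=x_i$ of order $m$. Put $K'=K\setminus\bigcup_{l\ne i}O_l$, a compact subset of $O_i$. For $s$ near $K'$, the structures $\xi_s$ are $m$-fibered over a fixed disk $B$ around $x$.

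Choose a filling bouquet of loops based at $x$. Take $k+1$ parallel copies $G_0,\dots,G_k$ of it that meet only at $x$, and that avoid $Q$ and all the points $x_l\ne x$. Remove from the loops a small neighborhood of $x$ inside $B$, and thicken the remaining arcs to disjoint thin strips. Let $W_j$ be the preimage of the strips of $G_j$. The sets $W_j$ are disjoint, and they stay away from the fibers over $Q$ and over all the $x_l$.

Fix $s_0\in K'$ and $j$. Suppose that the second alternative of Lemma~\ref{lem:annulus}(ii) holds for every arc of $G_j$. Then $\xi_{s_0}$ is homotopic within $\cF^m_{\{x\}}$ to an element of $\cF^m_{G_j}$. By Proposition~\ref{prop:filling}, the anchor $x$ is then terminal, which is a contradiction. So some component of $W_j$ contains a Legendrian core with twisting greater than $-m$. By Lemma~\ref{lem:annulus}(i), an isotopy supported in $W_j$ gives $\xi_{s_0}$ an anchor of order less than $m$.

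Now apply Lemma~\ref{lem:patch}. It covers $K'$ by finitely many connected open sets with anchors of order less than $m$, and it does not disturb the other anchors. We can therefore discard $O_i$. This decreases the number of non-terminal anchors of order $m$ and creates none of higher order. All orders are positive, so the process stops.
\end{proof}

\subsection{The vortex model}

\begin{theorem}\label{thm:model}
If $e>|\chi|/2$, then $\cV^1\to\cX$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:induction} with $Y_G=\cV^1_G$ and $X_G=\cF^1_G$. Condition (3) is Proposition~\ref{prop:filling}, and the conditions on $Y$ are Lemma~\ref{lem:model}(iii).

For $m\ge2$ we have $\delta_m<0$, so $\cV^m$ is empty. Hence all terminal anchors have order $1$, and Proposition~\ref{prop:anchors} gives condition (1).

For (2), take a $k$-dimensional family in $\cF^1_G$. Choose $k+1$ arcs of the band, different from the finitely many arcs that must be preserved. Shorten them slightly, so that they end in the neighborhood of $G$ over which the family is fibered. Thicken them to disjoint strips that miss $G$ and the arcs to be preserved. By Lemma~\ref{lem:bennequin} there is no core with twisting greater than $-1$, so the second alternative of Lemma~\ref{lem:annulus}(ii) always holds. Apply Lemma~\ref{lem:patch}, with $C$ containing the annulus over the shortened arc. Convex combinations of forms that vanish on $R$ also vanish on $R$. So the resulting structures are fibered near the whole arc.
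\end{proof}

\section{Transverse fibers}\label{sec:transverse}

In this section $e$ is arbitrary. We repeat the cutting argument with maximal self-linking in place of maximal twisting. Let $\cT_G\subset\cX$ be the space of structures for which the fibers over $G$ are positively transverse and maximal. By Lemma~\ref{lem:bennequin}, $\cH\subset\cT_G$.

\subsection{Transverse annuli}

\begin{lemma}\label{lem:transannulus}
Let $\xi\in\cX$, and let $\gamma$ be an arc that misses the cone points. Suppose that the fibers over its endpoints are positively transverse and maximal. Then an isotopy supported arbitrarily close to $A=\pi^{-1}(\gamma)$, and away from $\partial A$, makes all the fibers over $\gamma$ positively transverse.
\end{lemma}

\begin{proof}
The characteristic foliation of $A$ enters along one boundary component $c_0$ and leaves along the other, $c_1$. Neither $A$ nor any perturbation of it has a closed leaf. Indeed, a contractible closed leaf contradicts tightness, and an essential one has twisting $0$. So after a perturbation the foliation is Morse--Smale without closed leaves.

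For a region $S\subset A$, let $d_\pm(S)$ be the number of elliptic points minus the number of hyperbolic points of sign $\pm$. Let $c$ be an essential transverse curve crossed in the same direction as $c_0$, and let $A_c$ be the annulus between $c_0$ and $c$. By \cite{El},
\[
\slk(c)-\slk(c_0)=d_-(A_c)-d_+(A_c)=-2d_+(A_c).
\]
By maximality, $d_+(A_c)\ge0$ and $d_\pm(A)=0$.

Let $N_+$ be a regular neighborhood, with transverse boundary, of the union of $c_0$, the positive singular points and the stable separatrices of the positive hyperbolic points. Let $N_0$ be the component that contains $c_0$. Its boundary consists of $c_0$, one other essential curve $c$, and $n$ contractible curves. We have $d_+(N_0)=\chi(N_0)=-n$. The foliation enters each of the $n$ disks bounded by the contractible curves, so each has $d_+\le0$ by the Bennequin inequality \cite{El}. Thus $0\le d_+(A_c)\le-n$, and $n=0$.

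Every other component of $N_+$ is a neighborhood of a tree, since the elimination lemma \cite{Gi1,El} would turn a cycle into a closed leaf. Each such component contributes $1$ to $d_+(A)=0$, so there are none. Hence the positive singular points form a forest attached to $c_0$, and they can be cancelled in pairs. Reversing the orientation of $A$, the same argument cancels the negative ones.

We are left with a nonsingular foliation without closed leaves. By the Poincar\'e--Bendixson theorem, all its leaves run from $c_0$ to $c_1$. An isotopy of the annulus, fixed near the boundary, makes them transverse to the fibers.
\end{proof}

\subsection{Filling graphs}

\begin{proposition}\label{prop:transfilling}
If $G$ is filling, then $\cH\hookrightarrow\cT_G$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Let $N$ be a closed regular neighborhood of $G$. Let $\cT_N\subset\cT_G$ be the space of structures that are transverse over $N$. Pulling back by equivariant isotopies that squeeze $N$ towards $G$ shows that $\cT_N\hookrightarrow\cT_G$ is a homotopy equivalence.

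Let $\cB$ be the space of transverse contact structures on $\pi^{-1}(N)$ such that, for every face, the characteristic foliation of $\partial\widetilde V$ has negative asymptotic slope. We will show that $\cH$ and $\cT_N$ both restrict to $\cB$ with contractible fibers. Both are open in the space of plane fields, and restriction of forms has a continuous linear section. So both restriction maps are microfibrations. A microfibration with contractible fibers is a homotopy equivalence \cite[Lemma~2.2]{We}, and the proposition will follow. By a cutoff argument, in each fiber we may assume that the structures agree near $\pi^{-1}(N)$.

\emph{Step 1: $\cT_N$ restricts to $\cB$.} If the slope were zero, $\partial\widetilde V$ would have a closed meridional leaf, contradicting tightness. If it were positive, a small perturbation would make $\partial\widetilde V$ convex with positive dividing slope. This contradicts Theorem~\ref{thm:honda}(i) and Lemma~\ref{lem:bennequin}.

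\emph{Step 2: the fibers of $\cH\to\cB$.} By Section~\ref{sub:radial}, a transverse extension over a face is a pair $(\vartheta,w)$ on $\widetilde V$ that satisfies \eqref{eq:radial} and is equivariant under the deck group of $\widetilde V\to V$. The conditions on $\vartheta$ are as follows:
\begin{itemize}
\item $\vartheta=\theta$ on the core, and $R\vartheta>0$;
\item near the boundary, $\vartheta$ is constant along the prescribed lifts of the rays;
\item on the boundary, $\vartheta$ decreases along the characteristic foliation, oriented by $\psi$.
\end{itemize}
These conditions are convex. They can be met because negative slope means that the return map moves every point down. So $\partial\widetilde V$ is foliated by meridians transverse both to the fibers and to the characteristic foliation, and we can average over the deck group.

Given $\vartheta$, the function $w$ is prescribed near the boundary, where it is positive by the third condition. Its extensions that satisfy \eqref{eq:radial} form a nonempty convex set. So the fibers of $\cH\to\cB$ are contractible.

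\emph{Step 3: the fibers of $\cT_N\to\cB$.} Let $\xi\in\cT_N$, and let $\eta\in\cH$ agree with it near $\pi^{-1}(N)$. In the solid torus over each face, the level sets $D$ of $\vartheta$ are meridional disks with transverse boundary and radial characteristic foliation for $\eta$. We claim that $\slk_\xi(\partial D)=-1$.

Let $F$ be a fiber over $G$. A plane field $\zeta$ transverse to $F$ is trivialized along $F$ by the fibration framing. Let
\[
\epsilon(\zeta)\in H^2(M,F;\Q)\cong H_1(M\setminus F;\Q)
\]
be its relative Euler class. All elements of $\cH$ are homotopic through plane fields transverse to $F$, so $\epsilon$ is constant on $\cH$.

Write $\xi=g_1^*\eta_0$, with $\eta_0\in\cH$ and $g_t$ an isotopy. The curves $F$ and $g_1(F)$ are both maximal for $\eta_0$, so they have the same self-linking number. This means exactly that the homotopy $g_t^*\eta_0$ carries the trivialization of $\eta_0|_F$ to the trivialization of $\xi|_F$. Hence $\epsilon(\xi)=\epsilon(\eta_0)=\epsilon(\eta)$.

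On the other hand, up to an overall sign,
\[
\epsilon(\xi)-\epsilon(\eta)=\sum_{\text{faces}}\bigl(-1-\slk_\xi(\partial D)\bigr)\,[\text{core of }V].
\]
Each coefficient is nonnegative by the Bennequin inequality. Each core is a positive rational multiple of the regular fiber, which is nonzero in $H_1(M\setminus F;\Q)$. So all the coefficients vanish, as claimed.

The fiber through $\eta$ is therefore contained in a product of spaces $\cS$ as in Proposition~\ref{prop:solid}(b). This product is contractible and contains $\eta$, so it is the whole fiber.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transverse}}
We apply Proposition~\ref{prop:induction} with $X_G=\cT_G$ and $Y_G=\cH$ for all $G$. The conditions on $Y$ are trivial, and condition (3) is Proposition~\ref{prop:transfilling}. Condition (2) follows from Lemmas~\ref{lem:transannulus} and~\ref{lem:patch}, exactly as in the proof of Theorem~\ref{thm:model}. Here we use that convex combinations of forms positive on $R$ are positive on $R$.

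For (1), let $Q$ be the finite set of points to be preserved, and apply Proposition~\ref{prop:anchors}. Let $\chi_i$ be a partition of unity subordinate to the $O_i$. Let $\beta_i\ge0$ be a bump function around $x_i$ that vanishes near $Q$. Fix a connection form $\Theta$, and deform the defining forms $\alpha_s$ to
\[
\alpha_s+\varepsilon\sum_i\chi_i(s)\beta_i\Theta
\]
with $\varepsilon>0$ small. Where $\chi_i(s)>0$, the fiber over $x_i$ is now positively transverse.

It remains to check that this fiber is maximal. Since the anchor is terminal, there is a path in $\cF^{m_i}_{\{x_i\}}$ from $\ker\alpha_s$ to a model structure, whose defining form is nonnegative on $R$. Add a small positive multiple of $\Theta$ to all the forms in this path. We obtain a path of contact structures, all transverse to the fiber over $x_i$, that ends in $\cH$. A linear interpolation joins its initial point to our deformed structure and keeps this fiber transverse. By Lemma~\ref{lem:bennequin}, the fiber is maximal. \qed

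\section{Contactomorphism groups}\label{sec:groups}

In this section we deduce the remaining results. By Gray's theorem, $\Diff(M)$ fibers over the orbit of $\xi$ with fiber $\Cont(M,\xi)$; see \cite[Lemma~1.1]{GM}. We use two facts about diffeomorphism groups.

First, the circle action gives a homotopy equivalence $S^1\to\Diff_0(M)$ \cite{Ha1,Ha2,MS}.

Second, suppose that $M$ is a circle bundle. Let $\Aut(M)$ be the group of bundle automorphisms that cover orientation preserving diffeomorphisms of $\Sigma$. Every diffeomorphism of $M$ is isotopic to a fiber preserving one \cite{Wa}, and $\Aut(M)\hookrightarrow\Diff^+(M)$ is a homotopy equivalence \cite{Wa,Ha1,Ha2,EE}. In particular, $\Diff^+(M)$ preserves $\cX$.

\begin{lemma}\label{lem:reverse}
Suppose that $\delta_m\ne0$ for all $m\ge1$, and let $\xi\in\cH$. Then no contactomorphism of $\xi$ is isotopic to a fiber preserving diffeomorphism that reverses the orientation of the fibers.
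\end{lemma}

\begin{proof}
If there were one, then $\xi$ would be isotopic to a negatively transverse structure. So the structure $-\xi$ with the opposite coorientation would lie in $\cX$. By Proposition~\ref{prop:anchors}, $\xi$ is isotopic to a model $\eta$ of some weight $m$. Cutting off $f$, we may assume that $\eta$ comes from $\cV^m_G$ with $G$ filling. Then $\eta$ and $-\eta$ both lie in $\cF^m_G$. They have the same numbers $v$ and opposite numbers $r$. By Proposition~\ref{prop:filling}, $v=0$ for every face, and so $\delta_m=0$.
\end{proof}

The hypothesis holds if $e<0$, and also if $|\chi|/2<e<|\chi|$. For circle bundles in these ranges, it follows that $\Cont(M,\xi)\subset\Diff^+(M)$.

\subsection{Proof of Theorem~\ref{thm:BW}}
Let $G$ be a standard bouquet of $2g$ loops, and trivialize the bundle over it. By Theorem~\ref{thm:transverse} and the proof of Proposition~\ref{prop:transfilling}, we have $\cX\simeq\cB$.

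A transverse structure over $G$ has holonomies $a_i,b_i\in\widetilde{\mathcal D}$. As $N$ shrinks to $G$, the holonomy around the face, computed in a trivialization over the face, converges to $t\mapsto\prod[a_i,b_i](t)+e$; see \cite[\S1]{Gi2}. It decreases as $N$ shrinks, by \eqref{eq:radial}. So squeezing identifies $\cB$, up to homotopy, with the space of transverse contact germs along $G$ whose holonomies lie in $U_{g,e}$.

The holonomy map from germs to $\widetilde{\mathcal D}^{2g}$ is a fibration with contractible fibers. Indeed, a connection along an edge with given holonomy is a path with given endpoints in the contractible group $\widetilde{\mathcal D}$. Once the plane field along $\pi^{-1}(G)$ is fixed, the contact condition there is convex in its first derivatives. This proves (i).

For (ii) we use Wood's estimate \cite{Wo}. For $a\in\widetilde{\mathcal D}$, the function $a(t)-t$ has oscillation less than $1$. Therefore $\sup(a(t)-t)+\sup(a^{-1}(t)-t)<1$, and $\prod[a_i,b_i](t)<t+2g$ for all $t$. If $e\le-2g$, then $U_{g,e}=\widetilde{\mathcal D}^{2g}$, which is convex. So $\cX$ is contractible, and the fibration $\Diff^+(M)\to\cX$ shows that the second inclusion is a homotopy equivalence.

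By the equivariant version of Gray's theorem, $\Aut(M)$ fibers over the convex set of connection forms with $\Omega>0$, and the fiber is $\Cont(M,\Theta)$. So the composite inclusion is a homotopy equivalence, and hence so is the first. \qed

\subsection{Proof of Theorem~\ref{thm:vortex}}
By Theorem~\ref{thm:model} and Lemma~\ref{lem:model}(ii), we have $\cX\simeq\cP^1$. So $d\ge0$, and the fibration is \eqref{eq:bundle}.

These equivalences commute with the circle action, which acts on $\cP^1$ through the constants in $\cG$. The classifying space of $\Cont(M,\xi)\cap\Diff_0(M)$ is the homotopy quotient by $S^1$ of the component of $\xi$. It is therefore equivalent to a component of $\cP^1/\cG_0$, where $\cG_0\simeq S^1$ is the identity component of $\cG$. This quotient is a regular cover of $\Sym^d|\Sigma|$ with group $H^1(|\Sigma|;\Z)$. Moving one zero around a loop multiplies $\varphi$ by a map whose class is Poincar\'e dual to that loop, up to sign. So for $d\ge1$ the cover is the universal abelian cover. For $d=0$ each component is a point.

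If $|\Sigma|$ is a sphere, fix $\Theta$. The nonzero holomorphic sections form a $\C^*$-bundle $\C^{d+1}\setminus0$ over $\Sym^d|\Sigma|=\C P^d$. Since $\C^*\hookrightarrow\cG$ is a homotopy equivalence, $\cP^1\simeq S^{2d+1}$. \qed

\subsection{Proof of Corollary~\ref{cor:moduli}}
Since $d\ge1$, the space $\cX$ is connected. So $B\Cont(M,\xi)\simeq\cX\hq\Aut(M)$. Let the complex structure on $\Sigma$ vary in the definitions of $\cV^1$ and $\cP^1$. This does not change their homotopy types, and it makes the maps $\cX\leftarrow\cV^1\to\cP^1$ equivariant under $\Aut(M)$.

The kernel of $\Aut(M)\to\Diff^+(\Sigma)$ is $C^\infty(\Sigma,S^1)$. It acts freely on $\cP^1$, and by \eqref{eq:bundle} the quotient maps to $\Sym^d\Sigma$ with contractible fibers. This gives the first assertion.

For $d=1$, the homotopy quotient classifies the diffeomorphisms of $\Sigma$ that fix a point, and (i) follows from \cite{EE}. For $d\ge2$, the group $\pi_1\Sym^d\Sigma$ is abelian, so the universal abelian cover is simply connected. By Theorem~\ref{thm:vortex}, $\Cont(M,\xi)\cap\Diff_0(M)$ is connected and has the stated higher homotopy groups. Finally, $\pi_0\Cont(M,\xi)\to\pi_0\Diff^+(M)$ is onto because $\cX$ is connected. \qed

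\subsection{Proof of Corollary~\ref{cor:contractible}}
The base is the sphere with cone points of orders $2$, $3$ and $19$, so $|\chi|=\frac{13}{114}$. The Euler number is
\[
e=-2+\tfrac12+\tfrac23+\tfrac{17}{19}=\tfrac7{114},
\]
which lies between $|\chi|/2$ and $|\chi|$. The isotropy numbers of $K_\Sigma$ are $(1,2,18)$, and those of $L$ are $(1,2,17)$. So $E_1$ has $(k_1,k_2,k_3)=(0,0,1)$. Since $\delta_1=\frac1{19}$, we get $d=0$.

Thus $\cP^1$ is nonempty, and there is some $\xi\in\cH$. It is universally tight by Lemma~\ref{lem:bennequin}. By Theorem~\ref{thm:vortex}, $\Cont(M,\xi)\cap\Diff_0(M)$ is contractible.

By \cite{MS}, every diffeomorphism of $M$ is isotopic to an isometry of its $\widetilde{\mathrm{SL}}_2$ metric. Isometries preserve the fibration. Since the three orders are distinct, an isometry that preserves the orientation of the fibers induces the identity on the base, and so is a rotation along the fibers. By Lemma~\ref{lem:reverse}, every contactomorphism therefore lies in $\Diff_0(M)$. \qed

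\end{document}
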